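\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[text={6.5in,8.6in},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^N}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\step}[2]{\smallskip\noindent$\bullet~$\textsc{Step #1.} \textit{#2}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Harnack inequalities for fractional nonlinear diffusions]{Harnack inequalities and Aronson--B\'enilan estimates for fractional slow and fast diffusions with measurable kernels}
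\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonnegative, locally bounded, local weak solutions of $\partial_tu+Lu^m=0$ in dimension $N$, where $L$ is a symmetric nonlocal operator of order $2s$ with a measurable, time-independent kernel. We prove an intrinsic Harnack inequality for every $m>(N-2s)_+/N$ and show that this range is optimal. In contrast with the second order porous medium equation, no waiting time is needed. It follows that nonnegative ancient solutions are constant. For the Cauchy problem we then improve the Harnack inequality to the differential estimate $|\partial_tu|\le Cu/t$. This gives an Aronson--B\'enilan estimate for fractional fast diffusion and, for $m>1$, an upper bound with no local counterpart. The proofs are based on Green potentials and on the elliptic equation satisfied by time integrals of $u^m$.
\end{abstract}

\maketitle

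\section{Introduction}

Let $\Omega\subseteq\rn$ be open, $N\ge1$, and let $I$ be an interval. This paper deals with the pointwise behaviour of \emph{nonnegative} solutions of
\begin{equation}\label{eq}
\partial_tu+L(u^m)=0\quad\text{in }I\times\Omega,\qquad Lf(x):={\rm P.V.}\int_{\rn}[f(x)-f(y)]\,K(x,y)\rd y,
\end{equation}
where $m>0$ and $K$ is symmetric, measurable and comparable to $|x-y|^{-N-2s}$, with $0<s<1$. No initial or exterior condition is imposed. For $L=(-\Delta)^s$ this is the fractional porous medium equation if $m>1$ and the fractional fast diffusion equation if $m<1$.

Two pointwise inequalities are basic in the theory of $\partial_tu=\Delta u^m$, and both hold for $m>(N-2)_+/N$. The first is the \emph{intrinsic Harnack inequality}, in which the time scale depends on the solution. It goes back to DiBenedetto \cite{D}, and was proved for measurable coefficients by DiBenedetto, Gianazza and Vespri \cite{DGV1,DGV2}. The second is the estimate $\partial_tu\ge-Cu/t$ of Aronson and B\'enilan \cite{AB} for the Cauchy problem. For \emph{linear} nonlocal equations both topics are well understood: see \cite{BL,CK,KW} for the Harnack inequality, \cite{LW} for its time-insensitive form for global solutions, and \cite{WZ} for Li--Yau inequalities.

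Less is known about \eqref{eq} when $m\ne1$. Well-posedness and regularity for the Cauchy problem are treated in \cite{DQR,DQRV,VDQR}. Positivity and Harnack-type estimates for solutions of the Cauchy and Dirichlet problems can be found in \cite{BFV,BV1}. For local solutions, recent work has addressed boundedness \cite{DF} and continuity \cite{KLP,Li}. Closest to our subject is the paper by Cassanello, De Filippis and Stanko \cite{CDS}, who prove an \emph{integral} Harnack inequality and expansion of positivity in the fast diffusion regime. As far as we know, the pointwise Harnack inequality for local solutions has remained open, even for $L=(-\Delta)^s$. The same is true of the Aronson--B\'enilan estimate for $m<1$. Its classical proof uses the equation for the pressure, which is not available here, and homogeneity \cite{BC} bounds $\partial_tu$ from below only when $m>1$.

Our aim is to prove both inequalities for all
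\[
m>m_c:=\frac{(N-2s)_+}{N}.
\]
We start from the \emph{Green function method}, introduced in this context by Bonforte and V\'azquez \cite{BV2} and developed for fast diffusion in \cite{BII} and by Berchio, Bonforte and Grillo \cite{BBG}. In \cite{BBG} the equation is tested with Green potentials, time monotonicity turns the resulting integral bounds into pointwise ones, and an absorption lemma yields the smoothing effect. The method suits rough kernels, since $L$ maps Green potentials to bounded functions, which it need not do with smooth cut-offs. The obstacle is that local solutions have no time monotonicity. We therefore use monotonicity only for auxiliary Dirichlet solutions, and we also use Green potentials as barriers, in a comparison principle which retains the favourable part of the nonlocal interaction. The usefulness of that term is known from \cite{CCV,S}, and the treatment of tails which are only integrable in time follows \cite{KW}. To pass from the Harnack inequality to the differential estimate, we compare a solution with a rescaled copy of itself, whose scaling parameter tends to $1$ along the evolution.

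The method has two limitations: $K$ may not depend on time, and $u$ must be nonnegative in all of $\rn$.

The plan is as follows. Subsections \ref{11}--\ref{13} fix the assumptions, the elliptic facts we need and the notation. The results are stated in Section \ref{main}, and Section \ref{tech} contains the estimates on which they rest. The proofs are completed in Sections \ref{p1}, \ref{p2} and \ref{p3}. The comparison principle is proved in the Appendix.

\subsection{Assumptions and functional setting}\label{11}

The following hypothesis is always in force.

\begin{assum}\label{ass}
The kernel $K$ is measurable, $K(x,y)=K(y,x)$, and for some $s\in(0,1)$ and $\Lambda\ge1$
\[
\Lambda^{-1}\le K(x,y)\,|x-y|^{N+2s}\le\Lambda\qquad\text{for all }x\ne y.
\]
\end{assum}

We put $\omega(x):=(1+|x|)^{-N-2s}$ and denote by $L^1_\omega$ the space with norm $\|f\|_\omega:=\int_{\rn}|f|\,\omega\rd x$. The space $H^s_0(D)$ consists of the functions of $H^s(\rn)$ which vanish outside $D$. The form
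\[
\E(f,\varphi):=\frac12\iint[f(x)-f(y)][\varphi(x)-\varphi(y)]\,K(x,y)\rd x\rd y
\]
is well defined for $f\in H^s_{\rm loc}(\Omega)\cap L^1_\omega$ and $\varphi\in H_0^s(D)$, $D\Subset\Omega$. Equations and inequalities involving $L$ are understood in the corresponding weak sense.

If $u$ solves \eqref{eq} and $H,r>0$, then
\begin{equation}\label{scal}
H^{-1}u\big(t_0+H^{1-m}r^{2s}t,\;x_0+rx\big)
\end{equation}
solves the equation with kernel $r^{N+2s}K(x_0+rx,x_0+ry)$, which satisfies Assumption \ref{ass} with the same $\Lambda$.

\subsection{Green operators and related elliptic estimates}\label{12}

For $f\in L^2(B_r)$, let $\G_rf\in H^s_0(B_r)$ be the solution of $L\G_rf=f$ in $B_r$. The operator $\G_r$ is symmetric and preserves positivity. We use the following known facts.

\begin{prop}\label{ell}
Let $r>0$, $0<\vartheta<1$ and $1\le p<N/(N-2s)_+$.
\begin{itemize}
\item[(i)] $\|\G_rf\|_p\le C_{r,p}\|f\|_1$, and $\G_r1\le Cr^{2s}$.
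\item[(ii)] $\G_r\one_{B_{\vartheta r}}\ge c_\vartheta\,r^{2s}$ in $B_{\vartheta r}$.
\item[(iii)] If $g\in H^s_{\rm loc}(B_6)\cap L^1_\omega$ and $Lg\le0$ in $B_6$, then $\sup_{B_5}g\le C\|g_+\|_\omega$.
\end{itemize}
\end{prop}

Item (i) follows by integrating in time the upper bounds for the Dirichlet heat kernel, see \cite{CK}. Item (ii) follows from (i) and the weak Harnack inequality for supersolutions \cite{DKP1}, because
\[
\int_{B_{\vartheta r}}\G_r\one_{B_{\vartheta r}}\rd x=\sup_{0\ne\zeta\in H^s_0(B_r)}\frac{\big(\int_{B_{\vartheta r}}\zeta\rd x\big)^2}{\E(\zeta,\zeta)}\ge c_\vartheta\,r^{N+2s}.
\]
Item (iii) is the $L^1$ form of the local boundedness estimate for subsolutions \cite{DKP2,KMS}.

\subsection{Notation}\label{13}

The letters $c,C$ denote positive constants which may vary between occurrences. Unless otherwise indicated they depend only on $N,s,m,\Lambda$, and we then call them \emph{structural}. We write $B_r=B_r(0)$ and $f_\pm=\max\{\pm f,0\}$. Suprema and infima of functions are essential ones. We always set
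\[
v:=u^m,\qquad P(t):=\|v(t)\|_\omega,
\]
and likewise $v_i=u_i^m$, $\hat v=\hat u^m$, and so on.

\section{Main results}\label{main}

\subsection{Definition of local solutions and of mild solutions}

\begin{defi}
Let $\W(I\times\Omega)$ be the class of measurable $u:I\times\rn\to[0,\infty)$ such that, for all compact intervals $J\subseteq I$ and all open $\Omega'\Subset\Omega$,
\[
u\in C(J;L^1(\Omega'))\cap L^\infty(J\times\Omega'),\qquad v\in L^2(J;H^s(\Omega'))\cap L^1(J;L^1_\omega).
\]
We call $u\in\W(I\times\Omega)$ a \emph{local solution} in $I\times\Omega$ if
\begin{equation}\label{weak}
\int[u(t_2)-u(t_1)]\,\varphi\rd x+\int_{t_1}^{t_2}\E(v(t),\varphi)\rd t=0
\end{equation}
for all $t_1,t_2\in I$ and all $\varphi\in H^s(\rn)$ with compact support in $\Omega$.
\end{defi}

Local boundedness is only used qualitatively. By continuity in $L^1$, a bound which holds a.e.\ in a cylinder holds a.e.\ on each of its time slices. Identity \eqref{weak} is the local form of the dual equation used in \cite{BBG}:
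\begin{equation}\label{dual}
Lw=u(t_1)-u(t_2)\quad\text{in }\Omega,\qquad\text{where }w:=\int_{t_1}^{t_2}v\rd t .
\end{equation}

Let $B$ be a ball and $0\le u_0\in L^\infty(B)$. Nonlinear semigroup theory \cite{BII,CP} provides a solution $0\le u\in C([0,\infty);L^1(B))$ with $u(0)=u_0$ and $u=0$ outside $B$. It is nondecreasing with respect to $u_0$ and $B$, it satisfies \eqref{weak} for all $\varphi\in H^s_0(B)$, and
\[
\|u(t)\|_p\le\|u_0\|_p\quad(1\le p\le\infty),\qquad\int_0^\infty\E(v,v)\rd t\le\|u_0\|_{m+1}^{m+1}.
\]
Moreover, by \cite{BC},
\begin{equation}\label{mon}
t\mapsto t^{\frac1{m-1}}u(t)\quad\text{is nondecreasing if $m>1$ and nonincreasing if $m<1$.}
\end{equation}
If $0\le u_0\in L^1(\rn)\cap L^\infty(\rn)$, letting $B\uparrow\rn$ gives a solution of the Cauchy problem with the same properties on $B=\rn$. We call all these \emph{mild solutions}.

\subsection{Statement of the main results concerning Harnack inequalities}

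\begin{thm}[Intrinsic Harnack inequality without waiting time]\label{harnack}
Let $m>m_c$. There are structural constants $\gamma>1$ and $\kappa\in(0,1)$ with the following property. Let $u$ be a local solution in $I\times B_{8r}(x_0)$, let $t_0\in I$, and let $M>0$ satisfy
\[
\inf_{B_r(x_0)}u(t_0)\le M\le\sup_{B_r(x_0)}u(t_0).
\]
Put $\tau:=M^{1-m}r^{2s}$ and assume that $t_0-\tau/\kappa\in I$. Then
\begin{equation}\label{H}
\frac1\gamma\,\sup_{[t_0-\kappa\tau,\,t_0]\times B_r(x_0)}u\;\le\;M\;\le\;\gamma\inf_{B_r(x_0)}u(t)\qquad\text{for all }t\in[t_0,t_0+\kappa\tau]\cap I.
\end{equation}
\end{thm}

The usual choice is $M=u(t_0,x_0)>0$, where $x_0$ is a Lebesgue point of $u(t_0)$. No tail term appears in \eqref{H}. Since $t=t_0$ is allowed, we obtain in particular the elliptic-type inequality
\[
\sup_{B_r(x_0)}u(t_0)\le\gamma^2\inf_{B_r(x_0)}u(t_0).
\]
For $s=1$ and $m\ge1$ this is false, as the Gaussian and Barenblatt solutions show.

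\begin{prop}[Optimality of the range]\label{sharp}
Let $0<m\le m_c$ and let $u\not\equiv0$ be any mild solution in $\rn$. Then there are no constants $\gamma,\kappa$ for which $u$ has the property stated in Theorem \ref{harnack}.
\end{prop}

\begin{rem}
The lower bound in \eqref{H} cannot be extended backward in time, although this is possible for $s=1$ and $m_c<m<1$ \cite{DGV2}. Indeed, take a nontrivial mild solution in $\rn$ whose datum is supported outside $\overline{B_8}$, and extend it by zero for $t<0$. This is a local solution in $\R\times B_8$. By Proposition \ref{lower} below, $ct_0\le u(t_0)\le C$ in $B_1$ for small $t_0>0$, with constants depending on $u$. Hence $t_0/\tau\to0$ as $t_0\to0$, while $u$ vanishes at negative times.
\end{rem}

The next result needs no boundedness assumption at infinity. It too is false for $s=1$ and $m\ge1$, because of travelling waves.

\begin{cor}[Liouville theorem]\label{liou}
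Let $m>m_c$. Every local solution in $(-\infty,T)\times\rn$ is constant.
\end{cor}

\subsection{Aronson--B\'enilan estimates}

\begin{thm}[Two-sided differential Harnack inequality]\label{AB}
Let $m>m_c$, $m\ne1$. There is a structural constant $k$ such that, for every mild solution in $\rn$, the function $t^ku(t)$ is nondecreasing and $t^{-k}u(t)$ is nonincreasing. Equivalently,
\begin{equation}\label{ABineq}
|\partial_tu|=|Lu^m|\le\frac kt\,u\qquad\text{a.e.\ in }(0,\infty)\times\rn.
\end{equation}
\end{thm}

One half of the statement is \eqref{mon}. The new half is the lower bound on $\partial_tu$ for $m<1$, and the upper bound for $m>1$. The former is impossible for $m<m_c$, where solutions vanish in finite time \cite{DQRV}. The latter is impossible for $s=1$, because of moving free boundaries. The estimate passes to monotone limits, so it also holds for integrable data and for the weak dual solutions in $\rn$ constructed in \cite{BBG}. We do not determine the best value of $k$.

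\section{Technical results}\label{tech}

\subsection{Green potential estimates}

By Proposition \ref{ell}, a structural multiple $\phi$ of $\G_3\one_{B_2}$ satisfies
\begin{equation}\label{phi}
\phi\in H^s_0(B_3),\quad0\le\phi\le1,\quad\phi\ge c\ \text{ in }B_2,\quad0\le L\phi\le C\min\{\phi,\phi^{1/m}\}\ \text{ in }B_3.
\end{equation}
All our explicit barriers are built from $\phi$.

\begin{lem}\label{mp}
Let $g\in H^s_{\rm loc}(B_{2r})\cap L^1_\omega$ be nonnegative in $B_{2r}$, and let $Lg=f\in L^2(B_r)$ in $B_r$. Then
\[
\G_rf\le g+Cr^{2s}\int_{\rn\setminus B_{2r}}\frac{g_-(y)}{|y|^{N+2s}}\rd y\qquad\text{in }B_r.
\]
\end{lem}

\begin{proof}
In $B_r$ we have $Lg_+=f-h$, where $h(x):=\int g_-(y)K(x,y)\rd y\le C\int g_-(y)|y|^{-N-2s}\rd y$. The function $g_+-\G_r(f-h)$ is $L$-harmonic in $B_r$ and nonnegative outside. Testing with its negative part shows that it is nonnegative. It remains to use $\G_r1\le Cr^{2s}$.
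\end{proof}

\begin{lem}[Local $L^1$-stability]\label{mass}
Let $u$ be a local solution in $[t_1,t_2]\times B_8$. Then
\[
\int_{B_2}u(t_2)\rd x\le C\int_{B_6}u(t_1)\rd x+C\int_{t_1}^{t_2}P\rd t.
\]
\end{lem}

\begin{proof}
Let $w$ be as in \eqref{dual}, so that $\|w\|_\omega=\int_{t_1}^{t_2}P\rd t$, and put $\tilde w:=w-\G_6u(t_1)\le w$. Then $L\tilde w=-u(t_2)\le0$ in $B_6$. Proposition \ref{ell}(iii) gives $\tilde w\le\ell:=C\|w\|_\omega$ in $B_5$. We apply Lemma \ref{mp} with $r=5/2$ and $g=\ell-\tilde w$. Since $g_-\le w$ and $w\ge0$, we get
\[
\G_{5/2}\,u(t_2)\le\G_6u(t_1)+C\|w\|_\omega\qquad\text{in }B_{5/2}.
\]
Integrate over $B_2$, and use the symmetry of the Green operators and Proposition \ref{ell}(i)--(ii).
\end{proof}

\subsection{Key inequalities}

The next lemma is a Kato-type comparison principle. The right-hand side of \eqref{gain}, which is usually discarded, allows one to compare functions which are not sub- and supersolutions. The proof is in the Appendix.

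\begin{lem}[Comparison with a nonlocal gain]\label{comp}
Let $J=[t_1,t_2]$ and assume one of the following:
\begin{itemize}
\item[(a)] $D\Subset D'\Subset\Omega$, where $D,D'$ are balls, $u_1,u_2\in\W(J\times\Omega)$, and $v_1(t)\le v_2(t')$ in $D'\setminus D$ for a.e.\ $t,t'\in J$;
\item[(b)] $D=D'=\rn$, $0\le u_i\in C(J;L^1(\rn))\cap L^\infty(J\times\rn)$ and $\int_J\E(v_i,v_i)\rd t<\infty$ for $i=1,2$.
\end{itemize}
Suppose that $\partial_tu_i+Lv_i=f_i\in L^1(J\times D)$, when tested with bounded functions in $H^s_0(D)$. Suppose also that $u_1(t_1)\le u_2(t_1)$ in $D$ and that, for a.e.\ $(t,x)\in J\times D$,
\begin{equation}\label{gain}
(f_1-f_2)(t,x)+\int_{\rn\setminus D'}(v_1-v_2)_+(t,y)K(x,y)\rd y\le\int_{\rn}(v_2-v_1)_+(t,y)K(x,y)\rd y.
\end{equation}
Then $u_1\le u_2$ in $J\times D$.
\end{lem}

\begin{prop}[Fundamental lower bound]\label{lower}
There are structural constants $c_*,C_*,c>0$ such that the following holds. Let $u$ be a local solution in $[t_1,t_2]\times B_8$ and let $\theta\ge0$ be the absolutely continuous solution of
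\begin{equation}\label{ode}
\theta'=c_*P-C_*\theta^m,\qquad\theta(t_1)=0.
\end{equation}
Then $u(t)\ge c\,\theta(t)$ in $B_2$ for all $t\in[t_1,t_2]$.
\end{prop}

\begin{proof}
Choose $c_*$ so that $K(x,y)\ge c_*\omega(y)$ for $x\in B_3$. We use Lemma \ref{comp}(a) with $D=B_3$, $D'=B_4$, $u_1=\theta\phi^{1/m}$ and $u_2=u$. The integral on the left of \eqref{gain} vanishes. By \eqref{phi}, if $C_*$ is large,
\[
f_1=\theta'\phi^{1/m}+\theta^mL\phi\le(\theta'+C\theta^m)\phi^{1/m}\le c_*\big(P-\theta^m\|1\|_\omega\big)_+\le c_*\int(v-\theta^m\phi)_+\,\omega\rd y.
\]
Thus \eqref{gain} holds and $u\ge\theta\phi^{1/m}$.
\end{proof}

When $m<1$, a bound on $P$ gives no bound on the mass, which might be very concentrated. The pointwise estimate of \cite{BII,BBG} shows that part of a large mass must spread out.

\begin{lem}\label{spread}
Let $m_c<m<1$. There are structural $A_0,c>0$ such that, if $u$ is a local solution in $[-1,0]\times B_8$ with $\int_{B_6}u(-1)\rd x\ge A_0$, then $P\ge c$ a.e.\ in $[-\frac12,0]$.
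\end{lem}

\begin{proof}
Let $g\le u(-1)$ be the multiple of $u(-1)\one_{B_6}$ with integral $A_0$, and let $\underline u$ be the mild solution in $B_7$ with datum $g$. By Lemma \ref{comp}(a), $\underline u(t)\le u(t-1)$ for $0\le t\le1$.

Put $\psi:=\G_7\one_{B_6}$ and $X(t):=\int\underline u(t)\psi\rd x$. Since $\psi\ge c$ in $B_6$, H\"older's inequality gives
\[
X'=-\int_{B_6}\underline v\rd x\ge-CX^m,\qquad X(0)\ge cA_0.
\]
We fix $A_0$ so large that $X\ge1$ on $[0,1]$. As $\psi\le C$, it follows that $\|\underline v(t)\|_{1/m}\ge c$ on this interval.

By \eqref{mon}, $\underline v(t')\ge(t'/t)^{\frac m{1-m}}\underline v(t)$ for $t'<t$. Together with the dual equation, this yields
\[
(1-m)\,t\,\underline v(t)\le\int_0^t\underline v\rd t'=\G_7\big(g-\underline u(t)\big)\le\G_7g.
\]
Since $m>m_c$, we may pick $p$ with $1/m<p<N/(N-2s)_+$. Proposition \ref{ell}(i) gives $\|\underline v(t)\|_p\le C$ for $t\in[\frac12,1]$. Interpolating $L^{1/m}$ between $L^1$ and $L^p$, we find $\|\underline v(t)\|_1\ge c$ for such $t$, and the claim follows.
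\end{proof}

\begin{lem}[Growth lemma at a positive level]\label{growth}
Let $0<a\le b$. There is $\eta\in(0,1)$, depending also on $a,b$, with the following property. Let $u$ be a local solution in $[-1,0]\times\Omega$, where $B_4\Subset\Omega$. Let $\ell\in[a,b]$, $0<\mu\le b$, and $Y:=\pm(v-\ell)$ with either sign. Assume that $Y\ge0$ in $[-1,0]\times B_4$, that $Y\ge\mu$ on at least half of $[-1,-\frac12]\times B_1$, and that
\[
\int_{-1}^0\|Y_-(t)\|_\omega\rd t\le\eta\mu.
\]
Then $Y\ge\eta\mu$ in $[-\frac12,0]\times B_1$.
\end{lem}

\begin{proof}
Here constants may depend on $a,b$. Put $S(t):=\mu\,|\{Y(t)\ge\mu\}\cap B_1|$ and define
\[
\hat Y:=\theta(t)\phi-\xi(t),\qquad\theta'=c_1S-C_1\theta,\quad\xi'=C_2\|Y_-\|_\omega,\quad\theta(-1)=\xi(-1)=0.
\]
We shall fix $C_1,C_2$ first, then $c_1$, and finally $\eta$. Since $0\le\theta\le c_1|B_1|\mu$ and $0\le\xi\le C_2\eta\mu$, we have $|\hat Y|\le\frac12\min\{a,\mu\}$ when $c_1$ and $\eta$ are small. Then $\hat v:=\ell\pm\hat Y$ takes values in $[a/2,2b]$, so that $e:=\frac1m\hat v^{\frac1m-1}$ lies between positive constants $e_0,e_1$ which depend only on $a,b,m$. By \eqref{phi}, if $C_1$ is large, then in $B_3$
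\[
\pm(\partial_t\hat u+L\hat v)=e\,(\theta'\phi-\xi')+\theta L\phi\le e_1c_1S-e_0C_2\|Y_-\|_\omega.
\]
Since $\hat Y\le0$ outside $B_3$ and $\hat Y\le\mu/2$, for $x\in B_3$ we also have
\[
\int_{\rn\setminus B_4}(\hat Y-Y)_+K(x,y)\rd y\le C\|Y_-\|_\omega,\qquad\int_{\rn}(Y-\hat Y)_+K(x,y)\rd y\ge cS.
\]
Take $(u_1,u_2)=(\hat u,u)$ for the upper sign and $(u_1,u_2)=(u,\hat u)$ for the lower one. In both cases $v_1-v_2=\hat Y-Y$. If $C_2$ is large and $c_1$ is small, Lemma \ref{comp}(a) applies with $D=B_3$, $D'=B_4$, and gives $Y\ge\hat Y$ in $B_3$. For $t\ge-\frac12$ we have $\theta(t)\ge c_1\exp(-C_1)\int_{-1}^{-1/2}S\rd t\ge c\mu$. Hence $Y\ge(c-C_2\eta)\mu\ge\eta\mu$ in $[-\frac12,0]\times B_1$, for $\eta$ small.
\end{proof}

\begin{cor}\label{holder}
Let $0<a<b$ and $0<\rho\le1$. Let $u$ be a local solution in $[-1,0]\times B_2$ such that $a\le v\le b$ in $[-1,0]\times B_\rho$ and $P\le b$ in $[-1,0]$. There are $\alpha\in(0,s)$ and $C$, depending also on $a,b,\rho$, such that
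\[
\operatorname*{osc}_{[-r^{2s},0]\times B_r}v\le Cr^\alpha\qquad\text{for all }0<r\le\rho.
\]
\end{cor}

\begin{proof}
Fix $\delta\in(0,\frac14]$ with $\delta^{2s}\le\frac12$. For $r_0\le\rho/4$ put
\[
r_j:=r_0\delta^j,\qquad Q_j:=[-r_j^{2s},0]\times B_{4r_j},\qquad\mu_j:=(b-a)\delta^{\alpha j}.
\]
It is enough to construct nested intervals $[\ell_j,\ell_j+\mu_j]$, with $\ell_0=a$, which contain the values of $v$ on $Q_j$. Suppose this is done up to the index $j$, and rescale by \eqref{scal} with $H=1$, $r=r_j$. One of the functions $Y=v-\ell_j$, $Y=\ell_j+\mu_j-v$ is at least $\mu:=\mu_j/2$ on half of $[-1,-\frac12]\times B_1$. The previous steps give $Y_-(t,y)\le\mu_j[(|y|/4\delta)^\alpha-1]$ for $4\le|y|<\rho/r_j$. The region $|y|\ge\rho/r_j$ contributes at most $Cr_j^{2s}\le Cr_0^{2s}\mu_j$ to $\|Y_-(t)\|_\omega$. Thus $\|Y_-(t)\|_\omega\le\eta\mu$, provided $\alpha$ and $r_0$ are small, independently of $j$. By Lemma \ref{growth}, the values of $v$ on $Q_{j+1}$ lie in a subinterval of length $(1-\eta/2)\mu_j$. This is at most $\mu_{j+1}$ if $\alpha$ is small.
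\end{proof}

\begin{prop}[Local smoothing]\label{upper}
Let $m>m_c$, $A\ge1$, and let $u$ be a local solution in $[-1,0]\times B_8$ with $\int_{-1}^0P\rd t\le A$. If $m<1$, assume also that $\int_{B_6}u(-1)\rd x\le A$. Then $u\le C(A)$ in $[-\frac12,0]\times B_1$.
\end{prop}

\begin{proof}
Here constants may depend on $A$. There is $t_1\in[-1,-\frac34]$ with $\int_{B_6}u(t_1)\rd x\le C$. This is assumed if $m<1$, and follows from H\"older's inequality if $m\ge1$. By Lemma \ref{mass},
\begin{equation}\label{m2}
\int_{B_2}u(t)\rd x\le A'=A'(A)\qquad\text{for all }t\in[-\tfrac34,0].
\end{equation}
For $0\le\rho\le1$ let $Q_\rho:=[-\frac12-\frac\rho4,0]\times B_{1+\rho}$ and $Z(\rho):=\sup_{Q_\rho}u<\infty$. Fix $\rho<\rho'$ and put $d:=\rho'-\rho$ and $H:=Z(\rho')$, which we may assume positive. Define $r$ and $T$ by
\[
|B_r|=4A'/H,\qquad T:=H^{1-m}r^{2s}=CH^{1-m-\frac{2s}N}.
\]
The last exponent is negative because $m>m_c$. Hence there is a structural $\nu\ge N+2s$ such that $H\ge C'd^{-\nu}$, with $C'$ large, implies $4r\le d$ and $4T\le d$.

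Assume $H\ge C'd^{-\nu}$, take $(t_0,x_0)\in Q_\rho$, and let $\tilde u$ be given by \eqref{scal}. Then $Y:=1-\tilde v\ge0$ in $[-1,0]\times B_4$. By \eqref{m2}, at each time $Y\ge\mu:=1-2^{-m}$ on at least half of $B_1$. Finally,
\[
\int_{-1}^0\|Y_-\|_\omega\rd t\le\frac1H\int_{t_0-T}^{t_0}\int_{|y-x_0|\ge d}\frac{v(t,y)}{|y-x_0|^{N+2s}}\rd y\rd t\le\frac{C}{Hd^{N+2s}}\le\eta\mu
\]
if $C'$ is large. Lemma \ref{growth}, with $a=b=1$, gives $u\le\vartheta H$ in $[t_0-T/2,t_0]\times B_r(x_0)$, where $\vartheta:=(1-\eta\mu)^{1/m}<1$. Therefore, whatever the size of $H$,
\[
Z(\rho)\le\vartheta Z(\rho')+C'(\rho'-\rho)^{-\nu}\qquad\text{for all }0\le\rho<\rho'\le1.
\]
The absorption lemma \cite[Lemma 6.1]{Gi} yields $Z(0)\le C$.
\end{proof}

\section{Proof of Theorem \ref{harnack}}\label{p1}

In the first two steps $u$ is a local solution in $[-1,0]\times B_8$ such that
\begin{equation}\label{small}
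\inf_{B_1}u(0)\le\varepsilon_0,
\end{equation}
where $\varepsilon_0\in(0,1)$ is a structural constant to be chosen. Let $\theta$ solve \eqref{ode} with $t_1=-1$. By Proposition \ref{lower}, $\theta(0)\le C\varepsilon_0$.

\step{1}{The infimum controls the tail.} We have $\theta'\ge-C_*\theta^m$. If $m\le1$, integrating backward from $t=0$ gives $\theta\le C$ on $[-1,0]$. If $m>1$ and $\theta(t)>0$, we get $\theta(0)^{1-m}\le\theta(t)^{1-m}+(m-1)C_*$, so that $\theta\le1$ provided $\varepsilon_0$ is small. In all cases
\begin{equation}\label{tail}
\int_{-1}^0P\rd t=\frac1{c_*}\Big(\theta(0)+C_*\int_{-1}^0\theta^m\rd t\Big)\le A_1,
\end{equation}
with $A_1\ge1$ structural.

\step{2}{The infimum controls the supremum.} Let $m<1$ and suppose that $\int_{B_6}u(-1)\rd x\ge A_0$. By Lemma \ref{spread}, $\theta'\ge c-C_*\theta^m$ on $[-\frac12,0]$, so $\theta(0)$ is bounded below by a structural constant. We choose $\varepsilon_0$ so small that this is impossible. Hence, for every $m>m_c$, Proposition \ref{upper} applies and gives
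\begin{equation}\label{bound}
u\le C_0\qquad\text{in }[-\tfrac12,0]\times B_1,
\end{equation}
with $C_0\ge1$ structural.

\step{3}{Intrinsic scaling.} Let now $u$ be as in the theorem. Let $H>0$, $T:=H^{1-m}r^{2s}$, and suppose that $[t-T,t]\subseteq I$. By \eqref{scal}, the implication from \eqref{small} to \eqref{bound} becomes
\begin{equation}\label{impl}
\inf_{B_r(x_0)}u(t)\le\varepsilon_0H\quad\Longrightarrow\quad\sup_{[t-T/2,\,t]\times B_r(x_0)}u\le C_0H.
\end{equation}
We use the two values $H=M/\varepsilon_0$ and $H=M/(2C_0)$. For both of them $T/\tau$ is structural, and we fix $\kappa$ so that $2\kappa\le T/\tau\le1/\kappa$.

The first value, with $t=t_0$, gives $u\le C_0M/\varepsilon_0$ in $[t_0-\kappa\tau,t_0]\times B_r(x_0)$. For the second value let $t\in[t_0,t_0+\kappa\tau]\cap I$. Then $t_0\in[t-T/2,t]$ and $\sup_{B_r(x_0)}u(t_0)\ge M>C_0H$, so the conclusion of \eqref{impl} is false. It follows that $\inf_{B_r(x_0)}u(t)>\varepsilon_0M/(2C_0)$. This proves \eqref{H} with $\gamma=2C_0/\varepsilon_0$. $\Box$

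\section{Proofs of Proposition \ref{sharp} and Corollary \ref{liou}}\label{p2}

\noindent$\bullet~$\textsc{Proof of Proposition \ref{sharp}.} Let $u\not\equiv0$ be a mild solution in $\rn$ satisfying \eqref{H}, for the moment with any $m>0$. Let $t>0$ and let $x$ be a Lebesgue point of $u(t)$ with $M:=u(t,x)>0$. Choosing $r$ by $M^{1-m}r^{2s}=\kappa t$, we obtain
\begin{equation}\label{forward}
u\ge M/\gamma\qquad\text{in }[t,(1+\kappa^2)t]\times B_r(x).
\end{equation}
Since $u(t)\not\equiv0$ for small $t$, iteration shows that $u(t)\not\equiv0$ for all $t$. If $m\le m_c$, then $\sigma:=1-N(1-m)/(2s)\le0$, and \eqref{forward} gives
\[
\|u_0\|_1\ge cMr^N=c\,t^{\frac N{2s}}M^\sigma\ge c\,t^{\frac N{2s}}\|u_0\|_\infty^\sigma\qquad\text{for all }t>0.
\]
This is absurd for large $t$. $\Box$

\smallskip
\noindent$\bullet~$\textsc{Proof of Corollary \ref{liou}.} If $u\not\equiv0$, let $M>0$ be the value of some $u(t_0)$ at a Lebesgue point. Letting $r\to\infty$ in \eqref{H}, we find $u\le\gamma M$ for $t\le t_0$ and $u\ge M/\gamma$ for $t\ge t_0$. In particular, $t_0$ can be chosen arbitrarily close to $T$. For $t<t_0$, Lemma \ref{mass} rescaled to radius $R$ gives
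\[
M/\gamma\le C\sup_{\rn}u(t)+C(t_0-t)R^{-2s}(\gamma M)^m.
\]
Letting $R\to\infty$ we get $\sup_{\rn}u(t)\ge cM$. Then \eqref{H}, applied at time $t$, gives $\inf_{\rn}u(t)\ge cM$. Thus $u$ lies between two positive constants for $t\le t_0$. We apply Corollary \ref{holder} to $u(t_0+R^{2s}t,Rx)$ and let $R\to\infty$, to conclude that $u$ is constant for $t\le t_0$. $\Box$

\section{Proof of Theorem \ref{AB}}\label{p3}

Let $u\not\equiv0$ be a mild solution in $\rn$.

\step{1}{Normalization.} We saw after \eqref{forward} that $u(t)\not\equiv0$ for all $t$. Hence $P$ is positive, and it is continuous. The same holds for all rescalings of $u$, so Proposition \ref{lower} shows that $u(t)>0$ a.e., for every $t>0$.

Let $t>0$ and let $x$ be a Lebesgue point of $u(t)$ with $u(t,x)>0$. Apply \eqref{scal} with $t_0=0$, $x_0=x$, $H=u(t,x)/\varepsilon_0$ and $H^{1-m}r^{2s}=t/2$. We obtain a mild solution for which
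\begin{equation}\label{norm}
t=2,\qquad x=0,\qquad u(2,0)=\varepsilon_0.
\end{equation}
In this situation \eqref{tail} and Theorem \ref{harnack} give, for a structural $\rho\in(0,1]$,
\begin{equation}\label{n2}
\int_1^2P\rd t\le A_1,\qquad c\le u(2)\le C\quad\text{in }B_\rho.
\end{equation}

\step{2}{Comparability in time.} We claim that, for a structural $\gamma_1>1$,
\begin{equation}\label{star}
\gamma_1^{-1}u(t)\le u(\lambda t)\le\gamma_1u(t)\qquad\text{for all }t>0,\ 1\le\lambda\le2.
\end{equation}
By iteration, it suffices to consider $\lambda$ in a structural neighbourhood of $1$. The left inequality follows from \eqref{forward}, and for $m<1$ the right one follows from \eqref{mon}. So let $m>1$, and put $q:=1-1/m\in(0,1)$. We first show that
\begin{equation}\label{riccati}
P'\le C(\Theta+P^q)P,\qquad\Theta(t):=\sup_{x\in\rn}\frac{u^{m-1}(t,x)}{(1+|x|)^{2s}}.
\end{equation}
Let $V:=v+\varepsilon$ with $\varepsilon>0$. We test the equation with $V^q\omega$, which is a nondecreasing function of $u$; this is justified as in \eqref{chain} below. We get
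\[
\frac{\rm d}{{\rm d}t}\int\omega\int_0^u(\zeta^m+\varepsilon)^q\rd\zeta\rd x\le\iint_{V(x)>V(y)}[V(x)-V(y)]\,[V^q(y)\omega(y)-V^q(x)\omega(x)]\,K\rd x\rd y.
\]
Where the integrand is positive we have $1<V(x)/V(y)<(\omega(y)/\omega(x))^{1/q}$. If $|x-y|\le\frac12(1+|x|)$, the integrand is therefore at most
\[
CV^{1+q}(x)\,\omega(x)\,(1+|x|)^{-2}\,|x-y|^{2-N-2s}.
\]
For the remaining pairs $K(x,y)\le C\omega(x)$, so it is at most $CV(x)\omega(x)V^q(y)\omega(y)$. We integrate, let $\varepsilon\to0$ and use $\|v^q\|_\omega\le CP^q$. This proves \eqref{riccati} in the sense of distributions.

Now assume \eqref{norm} and let $\delta\in(0,\frac14]$. By \eqref{n2} there is $t_1\in(2-\delta,2)$ with $P(t_1)\le A_1/\delta$. Let $t_2\le2+\delta$ be maximal such that $P\le2A_1/\delta$ on $[t_1,t_2]$, and let $t_3:=\max\{t_2,2\}$. Then $\int_1^{t_3}P\rd t\le3A_1$. For $R\ge1$, the rescaled solution $u_R(t,x):=R^{-\frac{2s}{m-1}}u(t,Rx)$ satisfies $\|v_R(t)\|_\omega\le P(t)$. Proposition \ref{upper}, applied to every $u_R$ on $[t_3-1,t_3]$, shows that $\Theta\le C$ on $[t_1,t_2]$, with $C$ independent of $\delta$. By \eqref{riccati},
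\[
P(t_2)\le\frac{A_1}\delta\big(1+C\delta^{1-q}\big)<\frac{2A_1}\delta
\]
for a small structural $\delta$. Hence $t_2=2+\delta$, and $u\le C$ in $[2,2+\delta]\times B_1$. Scaling back, we obtain the right inequality in \eqref{star} for $\lambda\le1+\delta/2$.

\step{3}{A rescaled copy with a moving parameter.} Let $\varsigma:=\operatorname{sign}(1-m)$, and let $k\ge1$ be so large that $\lambda_0:=\gamma_1^{1/k}\le2$. For $t_0>0$ let $\lambda(t)$, $t\ge t_0$, solve
\[
t\lambda'=\lambda^{-|m-1|k}-\lambda,\qquad\lambda(t_0)=\lambda_0.
\]
This is a function of $t/t_0$ which decreases from $\lambda_0$ to $1$. Define
\[
\hat u(t,x):=\lambda(t)^{\varsigma k}\,u(\lambda(t)t,x).
\]
Since $(\lambda t)'=\lambda^{\varsigma k(m-1)}$, we have
\[
\partial_t\hat u+L\hat v=\varsigma k\frac{\lambda'}\lambda\,\hat u,\qquad0\le-k\frac{\lambda'}\lambda=\frac kt\big(1-\lambda^{-1-|m-1|k}\big)\le\frac{C_3k^2(\lambda-1)}t,
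\]
where $C_3:=1+|m-1|$. By \eqref{star}, $\varsigma(\hat u-u)\ge0$ at time $t_0$. We show in Step 4 that, if $k$ exceeds a structural constant, then
\begin{equation}\label{key}
\frac{C_3k^2(\lambda-1)}t\,\hat u(t,x)\le\int_{\rn}\big[\varsigma(\hat v-v)\big]_+(t,y)\,K(x,y)\rd y
\end{equation}
for all $t\ge t_0$ and a.e.\ $x$. Granting this, Lemma \ref{comp}(b) applies with $(u_1,u_2)=(u,\hat u)$ if $m<1$ and with $(u_1,u_2)=(\hat u,u)$ if $m>1$. It gives $\varsigma(\hat u-u)\ge0$ for all $t\ge t_0$.

Now fix $t$ and let $t_0$ vary in $(0,t]$. Then $\lambda(t)$ takes every value in $(1,\lambda_0]$, so that
\[
\varsigma\big(\lambda^{\varsigma k}u(\lambda t)-u(t)\big)\ge0\qquad\text{for all }t>0,\ 1<\lambda\le\lambda_0.
\]
Thus $t^ku$ is nondecreasing if $m<1$, and $t^{-k}u$ is nonincreasing if $m>1$. Taking also $k\ge1/|m-1|$, the theorem follows from this and \eqref{mon}.

\step{4}{Proof of \eqref{key}.} Fix $t$, and with it the number $\lambda\in(1,\lambda_0]$. Let $x$ be a Lebesgue point of both $u(t)$ and $u(\lambda t)$. Inequality \eqref{key} is invariant under the scaling of Step 1, so we may assume \eqref{norm}. By \eqref{n2} and \eqref{star},
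\[
c\le u\le C\quad\text{in }[1,4]\times B_\rho,\qquad P\le C\quad\text{in }[1,4].
\]
As $\lambda^k\le\gamma_1$, also $c\le\hat u(2)\le C$ in $B_\rho$. Here and below the constants do not depend on $k$.

By Corollary \ref{holder}, the function $w:=\int_2^{2\lambda}v\rd t$ satisfies
\[
\operatorname*{osc}_{B_r}w\le C(\lambda-1)r^\alpha\quad(0<r\le\rho),\qquad\sup_{B_\rho}w+\|w\|_\omega\le C(\lambda-1).
\]
Moreover $Lw=u(2)-u(2\lambda)$ by \eqref{dual}. For $2r\le\rho$ we apply Lemma \ref{mp} to $w-\inf_{B_{2r}}w$ and to $\sup_{B_{2r}}w-w$. Since $\alpha<2s$, we find
\[
\big|\G_r\big(u(2)-u(2\lambda)\big)\big|\le C(\lambda-1)r^\alpha\qquad\text{in }B_r.
\]
Let $\phi_r:=\G_r1$, so that $0\le\phi_r\le Cr^{2s}$ and $\int\phi_r\rd y\ge cr^{N+2s}$. Integration over $B_r$ gives
\[
\Big|\int\big(u(2)-u(2\lambda)\big)\phi_r\rd y\Big|\le C(\lambda-1)r^{N+\alpha}.
\]
On the other hand,
\[
\varsigma(\hat u-u)(2)=|\lambda^{\varsigma k}-1|\,u(2\lambda)+\varsigma\big(u(2\lambda)-u(2)\big),\qquad|\lambda^{\varsigma k}-1|\ge\frac{k(\lambda-1)}{\gamma_1}.
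\]
In $B_r$ we have $[\varsigma(\hat v-v)]_+\ge c[\varsigma(\hat u-u)]_+$ and $K(0,y)\ge cr^{-N-4s}\phi_r(y)$. The right-hand side of \eqref{key} is therefore at least
\[
cr^{-N-4s}\int\varsigma(\hat u-u)(2)\,\phi_r\rd y\ge c(\lambda-1)\,r^{-2s}\big(k-C_4r^{\alpha-2s}\big).
\]
We choose $r$ by $r^{2s-\alpha}=2C_4/k$, which is admissible for large $k$. The last expression then equals
\[
c\,(\lambda-1)\,k^{2+\frac\alpha{2s-\alpha}}.
\]
The left-hand side of \eqref{key} is at most $C(\lambda-1)k^2$. Hence \eqref{key} holds when $k$ exceeds a structural constant. $\Box$

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{comp}]
We double the time variable, as in \cite{O}. For $\delta>0$ and $a,b\ge0$ put
\[
\chi_\delta(z):=\min\Big\{1,\frac{(z-\delta)_+}\delta\Big\},\quad\Psi_\delta(a,b):=\int_b^a\chi_\delta(\zeta^m-b^m)\rd\zeta,\quad\tilde\Psi_\delta(a,b):=\int_b^a\chi_\delta(a^m-\zeta^m)\rd\zeta.
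\]
The function $\Psi_\delta$ is convex in $a$, and $\tilde\Psi_\delta$ is convex in $b$. Both lie in $[0,(a-b)_+]$ and tend to $(a-b)_+$ as $\delta\to0$. Let
\[
z:=v_1(t)-v_2(t'),\qquad\varphi:=\chi_\delta(z)\one_{D'}.
\]
Then $0\le\varphi\le1$ and $\varphi\in L^2(J\times J;H^s_0(D))$. In case (a) this holds because $z\le0$ in $D'\setminus D$. In case (b) it holds because $\varphi$ has finite energy and vanishes outside $\{v_1(t)>\delta\}$, whose measure is bounded.

By convexity and the equation, for small $h>0$,
\begin{align*}
\int_D\big[\Psi_\delta(u_1(t),u_2(t'))-\Psi_\delta(u_1(t-h),u_2(t'))\big]\rd x&\le\int_D[u_1(t)-u_1(t-h)]\,\varphi\rd x\\
&=\int_{t-h}^t\Big(\int_Df_1(\sigma)\varphi\rd x-\E(v_1(\sigma),\varphi)\Big)\rd\sigma.
\end{align*}
We divide by $h$ and use the convergence of Steklov averages. In the sense of distributions in $(t,t')$ we obtain
\begin{equation}\label{chain}
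\partial_t\int_D\Psi_\delta(u_1(t),u_2(t'))\rd x\le\int_Df_1(t)\varphi\rd x-\E(v_1(t),\varphi).
\end{equation}
In the same way,
\begin{equation}\label{chain2}
\partial_{t'}\int_D\tilde\Psi_\delta(u_1(t),u_2(t'))\rd x\le-\int_Df_2(t')\varphi\rd x+\E(v_2(t'),\varphi).
\end{equation}

The integrand of $\E(z,\varphi)$ is nonnegative on $D'\times D'$. There we keep only the pairs in which $\varphi>0$ at one point and $z<0$ at the other. For $x\in D$ and $y\notin D'$ we use $[z(x)-z(y)]\varphi(x)\ge-z(y)\varphi(x)$. This gives
\[
\E(z,\varphi)\ge\int_D\varphi(x)\Big(\int_{\rn}z_-(y)K(x,y)\rd y-\int_{\rn\setminus D'}z_+(y)K(x,y)\rd y\Big)\rd x.
\]
Adding \eqref{chain} and \eqref{chain2} and letting $\delta\to0$, we find
\begin{equation}\label{diag}
(\partial_t+\partial_{t'})\int_D\big(u_1(t)-u_2(t')\big)_+\rd x\le\int_D\mathcal N_+(t,t',x)\rd x,
\end{equation}
where
\[
\mathcal N(t,t',x):=f_1(t,x)-f_2(t',x)+\int_{\rn\setminus D'}z_+(y)K(x,y)\rd y-\int_{\rn}z_-(y)K(x,y)\rd y.
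\]

For a.e.\ small $h>0$, inequality \eqref{diag} can be integrated along the line $t'=t+h$. Choose a sequence of such $h\to0$ along which $v_2(\cdot+h)\to v_2$ and $f_2(\cdot+h)\to f_2$ almost everywhere. The first integral in $\mathcal N$ converges by dominated convergence, since $z_+\le v_1(t)$, and Fatou's lemma applies to the second. By \eqref{gain}, it follows that $\mathcal N_+(t,t+h,x)\to0$ for a.e.\ $(t,x)$. Moreover,
\[
\mathcal N_+(t,t+h,x)\le|f_1(t,x)|+|f_2(t+h,x)|+\int_{\rn\setminus D'}v_1(t,y)K(x,y)\rd y,
\]
and the right-hand side converges in $L^1$ with respect to $(t,x)$. Hence $\mathcal N_+(t,t+h,x)\to0$ in $L^1$. Since $u_1,u_2\in C(J;L^1(D))$, we conclude that
\[
\int_D(u_1-u_2)_+(t)\rd x\le\int_D(u_1-u_2)_+(t_1)\rd x=0\qquad\text{for all }t\in J.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} D.G. Aronson, Ph. B\'enilan, \emph{R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\rn$}, C. R. Acad. Sci. Paris S\'er. A-B 288 (1979).

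\bibitem{BL} R.F. Bass, D.A. Levin, \emph{Transition probabilities for symmetric jump processes}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{BC} Ph. B\'enilan, M.G. Crandall, \emph{Regularizing effects of homogeneous evolution equations}, in: Contributions to Analysis and Geometry, Johns Hopkins Univ. Press, 1981.

\bibitem{BBG} E. Berchio, M. Bonforte, G. Grillo, \emph{Smoothing effects and extinction in finite time for fractional fast diffusions on Riemannian manifolds}, arXiv preprint (2024).

\bibitem{BFV} M. Bonforte, A. Figalli, J.L. V\'azquez, \emph{Sharp global estimates for local and nonlocal porous medium-type equations in bounded domains}, Anal. PDE 11 (2018).

\bibitem{BII} M. Bonforte, P. Ibarrondo, M. Ispizua, \emph{The Cauchy--Dirichlet problem for singular nonlocal diffusions on bounded domains}, Discrete Contin. Dyn. Syst. 43 (2023).

\bibitem{BV1} M. Bonforte, J.L. V\'azquez, \emph{Quantitative local and global a priori estimates for fractional nonlinear diffusion equations}, Adv. Math. 250 (2014).

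\bibitem{BV2} M. Bonforte, J.L. V\'azquez, \emph{A priori estimates for fractional nonlinear degenerate diffusion equations on bounded domains}, Arch. Ration. Mech. Anal. 218 (2015).

\bibitem{CCV} L. Caffarelli, C.H. Chan, A. Vasseur, \emph{Regularity theory for parabolic nonlinear integral operators}, J. Amer. Math. Soc. 24 (2011).

\bibitem{CDS} F.M. Cassanello, F. De Filippis, C. Stanko, \emph{Integral Harnack inequality and expansion of positivity for fractional porous medium equation}, arXiv:2609.18809.

\bibitem{CK} Z.-Q. Chen, T. Kumagai, \emph{Heat kernel estimates for stable-like processes on $d$-sets}, Stochastic Process. Appl. 108 (2003).

\bibitem{CP} M.G. Crandall, M. Pierre, \emph{Regularizing effects for $u_t+A\varphi(u)=0$ in $L^1$}, J. Funct. Anal. 45 (1982).

\bibitem{DF} F. De Filippis, \emph{Local boundedness for weak solutions to fractional porous medium equation}, arXiv:2602.23001.

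\bibitem{DQR} A. de Pablo, F. Quir\'os, A. Rodr\'iguez, \emph{Nonlocal filtration equations with rough kernels}, Nonlinear Anal. 137 (2016).

\bibitem{DQRV} A. de Pablo, F. Quir\'os, A. Rodr\'iguez, J.L. V\'azquez, \emph{A general fractional porous medium equation}, Comm. Pure Appl. Math. 65 (2012).

\bibitem{D} E. DiBenedetto, \emph{Intrinsic Harnack type inequalities for solutions of certain degenerate parabolic equations}, Arch. Ration. Mech. Anal. 100 (1988).

\bibitem{DGV1} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Harnack estimates for quasi-linear degenerate parabolic differential equations}, Acta Math. 200 (2008).

\bibitem{DGV2} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.

\bibitem{DKP1} A. Di Castro, T. Kuusi, G. Palatucci, \emph{Nonlocal Harnack inequalities}, J. Funct. Anal. 267 (2014).

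\bibitem{DKP2} A. Di Castro, T. Kuusi, G. Palatucci, \emph{Local behavior of fractional $p$-minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

\bibitem{Gi} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{KW} M. Kassmann, M. Weidner, \emph{The parabolic Harnack inequality for nonlocal equations}, Duke Math. J. 173 (2024).

\bibitem{KLP} K. Kim, H.-S. Lee, H. Prasad, \emph{Local H\"older regularity for nonlocal porous media and fast diffusion equations with general kernel}, arXiv preprint (2025).

\bibitem{KMS} T. Kuusi, G. Mingione, Y. Sire, \emph{Nonlocal equations with measure data}, Comm. Math. Phys. 337 (2015).

\bibitem{Li} Z. Li, \emph{Continuity of solutions to nonlocal nonlinear diffusion equations}, arXiv:2611.11235.

\bibitem{LW} N. Liao, M. Weidner, \emph{Time-insensitive nonlocal parabolic Harnack estimates}, Proc. Lond. Math. Soc. (2025).

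\bibitem{O} F. Otto, \emph{$L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations}, J. Differential Equations 131 (1996).

\bibitem{S} L. Silvestre, \emph{H\"older estimates for solutions of integro-differential equations like the fractional Laplace}, Indiana Univ. Math. J. 55 (2006).

\bibitem{VDQR} J.L. V\'azquez, A. de Pablo, F. Quir\'os, A. Rodr\'iguez, \emph{Classical solutions and higher regularity for nonlinear fractional diffusion equations}, J. Eur. Math. Soc. 19 (2017).

\bibitem{WZ} F. Weber, R. Zacher, \emph{Li--Yau inequalities for general non-local diffusion equations via reduction to the heat kernel}, Math. Ann. 385 (2023).

\end{thebibliography}

\end{document}
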